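\documentclass[11pt, a4paper]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remarkintro}{Remark}
\newtheorem{exampleintro}{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\NNN}{\mathcal{N}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\VVV}{\mathcal{V}}
\newcommand{\inv}{^{-1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\co}{\colon\thinspace}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\CAT}{CAT(0)}
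\DeclareMathOperator{\Pc}{Pc}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\renewcommand{\proofname}{{\bf Proof}}

\title[Finite subgroups of profinite completions]{Finite subgroups of profinite completions of cubulated hyperbolic groups and Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a cubulated hyperbolic group or a finitely generated Coxeter group. We prove that every finite subgroup of the profinite completion $\wh G$ is conjugate to a subgroup of $G$, which is unique up to conjugacy in $G$. The cohomological methods available so far only reach solvable subgroups. It follows that Coxeter groups are finite subgroup conjugacy separable, which answers a question of Corson, Hughes, M\"oller and Varghese. The proof rests on a Helly property for convex sets in the completion of a cube complex. This property also shows that, for $G$ cubulated and hyperbolic, every homomorphism from a $2$-spherical Coxeter group to $\wh G$ is conjugate to a homomorphism into $G$.
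\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finitely generated residually finite group, viewed as a subgroup of its profinite completion $\wh G$. If $G$ acts properly and cocompactly on a $\CAT$ space, its finite subgroups are located by the Bruhat--Tits fixed point theorem. For trees, this theorem survives completion: Zalesskii and Mel'nikov \cite{ZM} showed that a finite group acting on a profinite tree fixes a vertex. In higher dimension, one is led to ask \emph{whether every finite subgroup of $\wh G$ is conjugate to a subgroup of $G$, unique up to conjugacy in $G$}.

Some hypothesis is needed, since the completion of a torsion-free group may contain torsion (see \cite{Lub}). The known positive results come from cohomology. For good groups of finite virtual cohomological dimension, Minasyan and Zalesskii \cite{MZ} treated subgroups of prime order, and Boggi and Zalesskii \cite{BZ} treated $p$-subgroups. The latter authors also reached solvable subgroups under further assumptions, which hold for virtually compact special groups that are hyperbolic or toral relatively hyperbolic. Their results are applied to Coxeter groups in \cite{HMV}. Acyclicity alone cannot take one further, because the alternating group of degree $5$ acts on an acyclic complex without fixed points (see \cite{FR}). Our first theorem removes the solvability assumption.

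We call a group {\bf cubulated} if it acts properly and cocompactly on a $\CAT$ cube complex. A hyperbolic group is cubulated if and only if it is virtually compact special, by \cite{Agol} and \cite[Lemma~7.14]{Wise}. Coxeter groups are always assumed to have finite rank, and a bar denotes closure in the profinite completion.

\begin{thmintro}\label{thmintro main}
Let $G$ be a cubulated hyperbolic group or a Coxeter group.
\begin{itemize}
\item[(1)] Every finite subgroup of $\wh G$ is conjugate to a subgroup of $G$.
\item[(2)] If $K\leq G$ is finite and $q\in\wh G$ satisfies $q\inv Kq\leq G$, then $q\in\ol{C_G(K)}\,G$.
\end{itemize}
\end{thmintro}

A group is {\bf finite subgroup conjugacy separable} if any two non-conjugate finite subgroups have non-conjugate images in some finite quotient. Corson, Hughes, M\"oller and Varghese \cite{CHMV} proved this property for even Coxeter groups, and asked whether all Coxeter groups have it.

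\begin{corintro}\label{corintro poset}
Let $G$ be as in Theorem~\ref{thmintro main}. Then the inclusion $G\subseteq\wh G$ induces an isomorphism between the posets of conjugacy classes of finite subgroups, and $G$ is finite subgroup conjugacy separable. Moreover, $C_{\wh G}(K)=\ol{C_G(K)}$ and $N_{\wh G}(K)=\ol{N_G(K)}$ for every finite $K\leq G$.
\end{corintro}

\begin{corintro}\label{corintro toral}
Let $G$ be a virtually compact special group that is hyperbolic relative to virtually abelian subgroups. Then every finite subgroup of $\wh G$ is conjugate to a subgroup of $G$.
\end{corintro}

\begin{remarkintro}
Chagas and Zalesskii \cite[Theorem~3.9]{CZ} showed that, in a subgroup separable cubulated hyperbolic group, non-conjugate infinite finitely generated subgroups stay non-conjugate in some finite quotient. To include finite subgroups, they assumed these to be solvable. By Corollary~\ref{corintro poset}, that assumption can be dropped.
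\end{remarkintro}

\noindent
The same methods apply to many infinite subgroups of $\wh G$. Recall that a Coxeter group is {\bf $2$-spherical} if any two of its simple reflections generate a finite group.

\begin{thmintro}\label{thmintro Helly}
Let $G$ be a cubulated hyperbolic group, or a Coxeter group with no irreducible affine parabolic subgroup of rank at least $3$. Let $F_1,\dots,F_k$ be subgroups of $\wh G$ such that $\la F_i,F_j\ra$ is finite for all $i,j$. Then $\la F_1,\dots,F_k\ra$ is conjugate to a subgroup of $G$. In particular, every homomorphism from a $2$-spherical Coxeter group to $\wh G$ is conjugate to a homomorphism into $G$.
\end{thmintro}

\begin{exampleintro}
Affine subgroups must be excluded here. Let $W=\ZZ^2\rtimes\mathrm{Sym}(3)$ be of type $\tilde A_2$, and let $\lambda\in\wh\ZZ\setminus\ZZ$. Multiplying translations by $\lambda$ defines a homomorphism $W\to\wh W$, and no conjugate of its image lies in $W$. Proposition~\ref{prop Coxeter Helly} gives the correct statement for an arbitrary Coxeter group.
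\end{exampleintro}

Our approach adapts an idea from Marquis' work on cyclic shifts \cite[\S 3]{Mar}. There, the conjugates of an element $w$ of a Coxeter group are indexed by chambers. The main tool is a set of chambers $\CCC_w$ which is built by taking combinatorial convex hulls, meets the $\CAT$ minimal set of $w$, and accounts for only finitely many conjugates of $w$. We attach a set $\CCC_K$ with these three features to a finite subgroup $K$ of a hyperbolic group $G$. Because of the finiteness, any point in the closure of $\CCC_K$ still conjugates $K$ into $G$. Because of the convexity, translates of such closures satisfy a Helly property, so that several subgroups can be conjugated into $G$ at once. Finally, two involutions generate a dihedral group, which is solvable, and the Feit--Thompson theorem provides enough involutions. For Coxeter groups, the role of $\CCC_K$ is played by neighbourhoods of the walls containing the minimal set.

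\begin{remarkintro}
Several other ingredients are borrowed. The action of a right-angled Coxeter group on a convex set is a form of the canonical completion of Haglund and Wise \cite{Hag,HW08}. Shepherd \cite{She} used related retractions to separate triple cosets, and commuting retractions are a tool from \cite{Min}. Section~\ref{section tame} recasts the solvable case of \cite{MZ,BZ} as Smith theory. Virtual retractions onto Coxeter groups are stated in \cite{Gen}. As \cite{HMV} reports a mistake in that paper, and as we need more precise information, we give an independent construction.
\end{remarkintro}

\begin{remarkintro}
We do not treat all virtually compact special groups. When $K$ permutes the factors of a product, the convex hull of its fixed set need not be cocompact under $C_G(K)$, and our argument does not apply.
\end{remarkintro}

The hyperbolic case of Theorems~\ref{thmintro main} and \ref{thmintro Helly} is proved in Section~\ref{section Helly}, together with the corollaries. The Coxeter case occupies Section~\ref{section Coxeter}.

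\section{Preliminaries}

\subsection{Completions}
Unless otherwise stated, $G$ is a cubulated hyperbolic group or a Coxeter group. In both cases it is residually finite and virtually torsion-free. Let $\NNN$ be the set of its torsion-free normal subgroups of finite index.

If $\Omega$ is a $G$-set with finitely many orbits and finite stabilisers, we set $\wh\Omega:=\varprojlim_{N\in\NNN}N\backslash\Omega$. An orbit $G/G_\omega$ is thereby replaced by $\wh G/G_\omega$. Hence $\wh\Omega=\wh G\,\Omega$, and
\begin{equation}\label{eq discrete}
\textrm{if $q\in\wh G$, $\omega\in\Omega$ and $q\omega\in\Omega$, then $q\in G$.}
\end{equation}
If $Z\subseteq\Omega$ is a finite union of orbits of a subgroup $H$, then $\ol Z=\ol HZ$.

\begin{lemma}\label{lemma abelian}
If $H$ is finitely generated and virtually abelian, then every finite subgroup $F$ of $\wh H$ is conjugate to a subgroup of $H$.
\end{lemma}
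\begin{proof}
Let $T$ be a free abelian normal subgroup of finite index. As $\wh T$ is torsion-free, $F$ embeds in $H/T$, and we may assume that $H/T=F$. For $i\geq 1$ the group $H^i(F,T)$ is finite, so $H^i(F,\wh T)=H^i(F,T)\otimes\wh\ZZ=H^i(F,T)$. The case $i=2$ shows that $H$ splits over $T$. The case $i=1$ shows that every complement of $\wh T$ in $\wh H$ is conjugate to one in $H$.
\end{proof}

\subsection{The complex $\wh X$}
Let $X$ be the barycentric subdivision of a $\CAT$ cube complex on which $G$ acts properly and cocompactly (hyperbolic case), or of the Davis complex (Coxeter case). The vertices of $X$ are the cells of the original complex. The vertices of each simplex are ordered by inclusion, and $G$ preserves these orders. For a finite subgroup $K\leq G$, the fixed set $X^K$ is a nonempty convex subcomplex, and is therefore contractible.

Completing the set of simplices in each dimension yields a profinite complex $\wh X$ with an action of $\wh G$. The stabiliser of a simplex $q\sigma$ is $qG_\sigma q\inv$. For a closed subcomplex $Z\subseteq\wh X$ and a prime $p$, we let $C^*(Z)$ be the complex of locally constant cochains with values in $\FF_p$. We call $Z$ {\bf connected} if it is nonempty and all its $0$-cocycles are constant. We call it {\bf acyclic} if moreover $C^*(Z)$ has no cohomology in positive degrees, for every $p$.

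\subsection{Special subgroups}\label{subsection special}
Let $\VVV$ be the vertex set of the above cube complex (hyperbolic case), or of the Niblo--Reeves complex \cite{NR} (Coxeter case). The action of $G$ on $\VVV$ is proper, with finitely many orbits of hyperplanes, which we call {\bf walls}. A wall is {\bf adjacent} to a vertex if it is dual to an edge at that vertex.

Given $N\in\NNN$, the {\bf class} of a wall is its $N$-orbit. We call $N$ {\bf special} if any two distinct walls adjacent to a common vertex satisfy the following:
\begin{itemize}
\item[(S1)] they have distinct classes;
\item[(S2)] if some $N$-translate of one crosses the other, then they cross.
\end{itemize}
Special subgroups exist by \cite[Theorem~1.1]{Agol} and \cite[Theorem~1.2]{HW10} respectively, combined with \cite[Proposition~3.10]{HW08}. Any member of $\NNN$ contained in a special subgroup is special.

Fix a special $N$, and let $\AAA$ be the finite set of classes. Let $R$ be the right-angled Coxeter group on $\AAA$ in which two generators commute when they contain crossing walls. The group $G/N$ permutes $\AAA$, and so acts on $R$; we write this action as $r\mapsto{}^gr$. For $A\subseteq\AAA$, set $R_A:=\la A\ra$, and let $\pi_A\co R\to R_A$ be the retraction killing the other generators. We write $\st(a)$ for the set of generators commuting with $a$, including $a$.

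For $x\in\VVV$ and $a\in\AAA$, let $xa$ be the vertex reached from $x$ by crossing the adjacent wall of class $a$ if there is one, and set $xa:=x$ otherwise. By (S2), edges at $x$ with distinct commuting classes span a square. Therefore,
\begin{equation}\label{eq adjacent}
\textrm{if $b\in\st(a)$, then $x$ and $xb$ are adjacent to the same walls of class $a$.}
\end{equation}
This gives a right action of $R$ on $\VVV$ that commutes with $N$.

Choose a base vertex $x_0$, and let $\varphi(x)\in R$ be the product of the classes crossed by an edge path from $x_0$ to $x$. This does not depend on the path, as the cube complex is simply connected. Writing $\varphi(g):=\varphi(gx_0)$ for $g\in G$, we have
\begin{equation}\label{eq phi}
x_0\varphi(x)=x,\qquad \varphi(xa)\in\{\varphi(x),\varphi(x)a\},\qquad \varphi(gx)=\varphi(g)\,{}^g\varphi(x).
\end{equation}
In particular $\varphi$ is a homomorphism on $N$, and it extends to a continuous map $\wh G\to\wh R$.

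Finally, $R$ is good in the sense of Serre, being virtually compact special (see \cite[Proposition~3.8]{MZ}). We use this in the following form: if $R'\leq R$ has finite index and $j\geq 1$, then every class in $H^j(R',\FF_p)$ vanishes on some finite index subgroup.

\section{Tame subgroups}\label{section tame}
We call a finite subgroup $F\leq\wh G$ {\bf tame} if $\wh X^F$ is connected. A tame subgroup fixes a vertex of $\wh X$, and is therefore conjugate to a subgroup of $G$. In this section, we reduce Theorem~\ref{thmintro main} to the following two conditions.
\begin{itemize}
\item[(Ac)] For every finite $K\leq G$, the complex $\ol{X^K}$ is acyclic.
\item[(He)] If $F_1,\dots,F_k$ are subgroups of a finite subgroup of $\wh G$, and $\la F_i,F_j\ra$ is tame for all $i,j$ (including $i=j$), then $\la F_1,\dots,F_k\ra$ is tame.
\end{itemize}

\begin{lemma}\label{lemma fixed}
Let $K\leq G$ be finite.
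\begin{itemize}
\item[(1)] For $N\in\NNN$, the group $C_N(K)$ is the stabiliser of $X^K$ in $N$, and the image of $X^K$ in $N\backslash X$ is $C_N(K)\backslash X^K$. In particular, $\ol{X^K}=\ol{C_G(K)}X^K$.
\item[(2)] $K$ is tame if and only if $\wh X^K=\ol{X^K}$.
\item[(3)] If $K$ is tame and $q\inv Kq\leq G$, then $q\in\ol{C_G(K)}\,G$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that $\sigma$ and $n\sigma$ lie in $X^K$, with $n\in N$. For $k\in K$, the commutator $k\inv n\inv kn$ lies in $N\cap G_\sigma=\{1\}$. This proves (1).

The complex $\ol{X^K}$ is connected, since it contains the connected complex $X^K$ as a dense subset. Conversely, let $K$ be tame and let $N\in\NNN$. Let $U$ be the set of simplices of $\wh X^K$ whose image in $N\backslash X$ lies in that of $X^K$. It is an open and closed subcomplex. Take a simplex of $\wh X^K$ with a vertex in $U$, and lift its image to a simplex $\tau$ of $X$ with a vertex $v\in X^K$. For $k\in K$ we have $k\tau=n\tau$ for some $n\in N$. Then $nv=kv=v$, so $n=1$ and $\tau\in X^K$. The indicator function of the vertices of $U$ is thus a cocycle, and $U=\wh X^K$. As $N$ is arbitrary, (2) follows.

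For (3), let $v$ be a vertex of $X$ fixed by $q\inv Kq$. Then $qv\in\wh X^K=\ol{C_G(K)}X^K$, and \eqref{eq discrete} applies.
\end{proof}

The next lemma is our means of checking (Ac).

\begin{lemma}\label{lemma acyclic}
Let $K\leq G$ be finite, let $N$ be special, and set $H:=C_N(K)$. Let $A\subseteq\AAA$ satisfy $\varphi(H)\subseteq R_A$, and let $Y\subseteq\VVV$ be a finite union of $H$-orbits containing $x_0$. Assume that $Y$ carries a right action $*$ of $R_A$ commuting with $H$, such that $x_0*\varphi(h)=hx_0$ for all $h\in H$. Then $\ol{X^K}$ is acyclic.
\end{lemma}
\begin{proof}
Let $R$ act on $Y$ through $\pi_A$. The stabiliser $R'$ of the point $Hx_0$ of $H\backslash Y$ has finite index in $R$. As $H$ acts freely on $\VVV$, the equation $x_0*r=\rho(r)x_0$ defines a homomorphism $\rho\co R'\to H$, and $\rho\circ\varphi$ is the identity on $H$.

By Lemma~\ref{lemma fixed}(1) and the contractibility of $X^K$, the cohomology of $\ol{X^K}$ is the direct limit of the groups $H^*(H\cap N',\FF_p)$, over the subgroups $N'\leq N$ in $\NNN$. Let $c\in H^j(H\cap N',\FF_p)$ with $j\geq 1$. Its pullback to $\rho\inv(H\cap N')$ vanishes on some finite index subgroup $R''$. Choose $N''\leq N'$ in $\NNN$ with $\varphi(N'')\subseteq R''$. Then $c=\varphi^*\rho^*c$ vanishes on $H\cap N''$.
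\end{proof}

\begin{lemma}\label{lemma Smith}
Assume {\rm (Ac)}. Let $F\leq\wh G$ be finite, with a tame normal subgroup $F_0$ such that $F/F_0$ is solvable. Then $F$ is tame.
\end{lemma}
\begin{proof}
By induction, we may assume that $C:=F/F_0$ has prime order $p$. By Lemma~\ref{lemma fixed}(2), the complex $Z:=\wh X^{F_0}$ is a translate of some $\ol{X^K}$, and so it is acyclic. The group $C$ acts on $Z$ with fixed set $Z^C=\wh X^F$.

A cochain vanishing on $Z^C$ is supported in an invariant compact open set on which $C$ acts freely. Such a set has an open and closed fundamental domain. Hence the kernel of the surjection $C^*(Z)\to C^*(Z^C)$ is, in each degree, a directed union of free $\FF_p[C]$-modules. The bounded complexes $C^*(Z)$ and $C^*(Z^C)$ therefore have the same Tate hypercohomology (compare \cite[VII.10]{Brown}). For the first one, it has dimension $1$ in each degree. For the second one, on which $C$ acts trivially, it is $\bigoplus_jH^j(Z^C)$ in each degree. Thus $Z^C$ is connected.
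\end{proof}

\begin{prop}\label{prop reduction}
Assume {\rm (Ac)} and {\rm (He)}. Then every finite subgroup of $\wh G$ is tame, and Theorem~\ref{thmintro main} holds for $G$.
\end{prop}
\begin{proof}
Let $F\leq\wh G$ be finite. The trivial group is tame, so $F$ has a maximal tame normal subgroup $F_0$. Suppose that $F/F_0$ has even order, and let $F_1,\dots,F_k$ be the preimages in $F$ of its subgroups of order $2$. Each quotient $\la F_i,F_j\ra/F_0$ is generated by two involutions, and hence is solvable. By Lemma~\ref{lemma Smith} and (He), the normal subgroup $\la F_1,\dots,F_k\ra$ is tame, which contradicts the choice of $F_0$.

Thus $F/F_0$ has odd order. It is solvable by the Feit--Thompson theorem \cite{FT}, so $F$ is tame by Lemma~\ref{lemma Smith}. The second part of Theorem~\ref{thmintro main} now follows from Lemma~\ref{lemma fixed}(3).
\end{proof}

\section{A profinite Helly property}\label{section Helly}
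We begin with a statement about right-angled Coxeter groups, which serves for both classes of groups.

\begin{lemma}\label{lemma Helly R}
Let $A_1,\dots,A_k\subseteq\AAA$. Then $\bigcap_i\ol{R_{A_i}}=\ol{R_{\bigcap_iA_i}}$. Moreover, if the cosets $r_i\ol{R_{A_i}}$ in $\wh R$ pairwise intersect, then they have a common point.
\end{lemma}
\begin{proof}
The maps $\pi_A$ extend to retractions $\wh R\to\ol{R_A}$, and $\pi_A\pi_{A'}=\pi_{A\cap A'}$. This gives the first claim. For the second, we use induction on $k$. After a translation, we may assume that $r_1=1$. As every coset meets the first one, we may also assume that all $r_i$ lie in $\ol{R_{A_1}}$. Then $\pi_{A_1}$ maps $r_i\ol{R_{A_i}}$ into $r_i\ol{R_{A_i}}\cap\ol{R_{A_1}}$. It remains to apply $\pi_{A_1}$ to a common point of the last $k-1$ cosets.
\end{proof}

From now until the proofs of the corollaries, $G$ is a cubulated hyperbolic group. Then $G$ has finitely many orbits in $\VVV$. For each special $N$, the right action of $R$ extends to an action of $\wh R$ on $\wh\VVV$, and $\varphi$ extends to a continuous map $\wh\VVV\to\wh R$ satisfying \eqref{eq phi}. We call $Z\subseteq\VVV$ {\bf convex cocompact} if it is nonempty, convex in the $1$-skeleton, and a finite union of orbits of its stabiliser.

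\begin{lemma}\label{lemma convex}
Let $Z$ be convex cocompact, and take the base vertex $x_0$ in $Z$.
\begin{itemize}
\item[(1)] Let $N$ be special. For $z\in Z$, set $z*a:=za$ if $za\in Z$, and $z*a:=z$ otherwise. This defines a right action of $R$ on $Z$, commuting with the stabiliser $H$ of $Z$ in $N$, and $x_0*\varphi(z)=z$ for all $z\in Z$.
\item[(2)] For every sufficiently small special subgroup $N'$, there is a set $A$ of $N'$-classes such that $Z=x_0R_A$.
\end{itemize}
\end{lemma}
\begin{proof}
By convexity, an edge at a vertex of $Z$ stays in $Z$ exactly when its wall separates two vertices of $Z$. Together with \eqref{eq adjacent}, this shows that $*$ respects the relations of $R$. Following a path from $x_0$ to $z$ inside $Z$ gives $x_0*\varphi(z)=z$. This proves (1).

Call an edge of class $a$ at $x\in\VVV$ \emph{active} if $a$ moves the point $x_0*\varphi(x)$. The set of points moved by $a$ is invariant under $\st(a)$. Hence this notion depends neither on the choice of endpoint nor on the choice of edge dual to a given wall, and we may speak of active walls. An edge at a vertex of $Z$ is active if and only if it stays in $Z$.

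Let $N'\leq N$ be any member of $\NNN$ such that $\varphi(N')$ acts trivially on the finite set $H\backslash Z$. For $n\in N'$ there is some $h\in H$ with $x_0*\varphi(nx)=h(x_0*\varphi(x))$ for all $x$. Thus $N'$ preserves the set of active walls, and we may take for $A$ the set of their $N'$-classes.
\end{proof}

\begin{prop}\label{prop Helly}
Let $Z_1,\dots,Z_k\subseteq\VVV$ be convex cocompact.
\begin{itemize}
\item[(1)] If $q_1,\dots,q_k\in\wh G$ and the sets $q_i\ol{Z_i}$ pairwise intersect, then they have a common point.
\item[(2)] If $\bigcap_iZ_i\neq\emptyset$, then $\bigcap_i\ol{Z_i}=\ol{\bigcap_iZ_i}$.
\end{itemize}
\end{prop}
\begin{proof}
By Lemma~\ref{lemma convex}(2), we may choose $N$ so that each $Z_i$ is an orbit of some $R_{A_i}$. Then $q_i\ol{Z_i}=y_i\ol{R_{A'_i}}$, where $y_i\in q_i\ol{Z_i}$ and $A_i'={}^{q_i}A_i$. By \eqref{eq phi}, the map $\varphi$ sends this set into the coset $\varphi(y_i)\ol{R_{A'_i}}$. In the situation of (1), these cosets pairwise intersect, so they have a common point $r$ by Lemma~\ref{lemma Helly R}. Since $x_0\varphi(y_i)=y_i$, the point $x_0r$ lies in every $y_i\ol{R_{A'_i}}$.

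For (2), take $x_0\in\bigcap_iZ_i$ and set $A:=\bigcap_iA_i$. If $y\in\bigcap_i\ol{Z_i}$, then $\varphi(y)\in\ol{R_A}$ by Lemma~\ref{lemma Helly R}. Hence $y=x_0\varphi(y)$ lies in the closure of $x_0R_A\subseteq\bigcap_iZ_i$.
\end{proof}

For a finite subgroup $K\leq G$, let $\CCC_K\subseteq\VVV$ be the convex hull of the vertices of the $K$-invariant cubes. The group $C_G(K)$ acts cocompactly on the convex set $X^K$, and so is quasiconvex. A quasiconvex subgroup of $G$ acts cocompactly on a convex subcomplex containing any prescribed finite set (see \cite[Theorem~H]{Hag} or \cite{SW}). Hence $\CCC_K$ is a finite union of $C_G(K)$-orbits. In particular, it is convex cocompact, the elements of $K$ have bounded displacement on it, and
\begin{equation}\label{eq CK}
\ol{\CCC_K}=\ol{C_G(K)}\,\CCC_K.
\end{equation}

A vertex of $\wh X$ has the form $q\sigma$ for a cube $\sigma$. Its {\bf corners} are the points $qx\in\wh\VVV$, where $x$ is a vertex of $\sigma$. The corners of any vertex of $\ol{X^K}$ lie in $\ol{\CCC_K}$.

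\begin{prop}\label{prop hyperbolic}
Let $F_1,\dots,F_k\leq\wh G$ be such that all the groups $\la F_i,F_j\ra$ are finite and tame. Then $F:=\la F_1,\dots,F_k\ra$ is conjugate to a subgroup of $G$. If $F$ is finite, then it is tame.
\end{prop}
\begin{proof}
Write $F_i=q_iK_iq_i\inv$ with $K_i\leq G$, so that $\wh X^{F_i}=q_i\ol{X^{K_i}}$. The corners of a vertex fixed by $\la F_i,F_j\ra$ lie in both $q_i\ol{\CCC_{K_i}}$ and $q_j\ol{\CCC_{K_j}}$. By Proposition~\ref{prop Helly}(1), all these sets have a common point $qx$, with $q\in\wh G$ and $x\in\VVV$. By \eqref{eq CK} and \eqref{eq discrete}, we have $q_i\inv q=c_ig_i$ for some $c_i\in\ol{C_G(K_i)}$ and $g_i\in G$. Then $q\inv F_iq=g_i\inv K_ig_i\leq G$ for every $i$.

Now let $F$ be finite. After conjugating, we may assume that $F\leq G$. The set $Z:=\bigcap_i\CCC_{F_i}$ contains $\CCC_F$ and is invariant under $C_G(F)$. We claim that it is a finite union of $C_G(F)$-orbits. Fix $x\in\VVV$, and consider the elements $g\in G$ with $gx\in Z$. Each $f\in\bigcup_iF_i$ has bounded displacement on $Z$, so by properness $g\inv fg$ takes only finitely many values. Two elements $g$ giving the same values for all $f$ lie in the same coset $C_G(F)g$. The claim follows.

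Let $\sigma$ be a vertex of $\wh X^F$. It lies in each $\ol{X^{F_i}}$, so by Proposition~\ref{prop Helly}(2) its corners lie in $\ol Z=\ol{C_G(F)}Z$. Choose $c\in\ol{C_G(F)}$ such that $c\inv\sigma$ has a corner in $Z$. By \eqref{eq discrete}, $c\inv\sigma$ is a vertex of $X$, and it is fixed by $F$. Thus every vertex of $\wh X^F$ lies in the connected complex $\ol{X^F}$, and $F$ is tame.
\end{proof}

\noindent
{\bf Proof of Theorems~\ref{thmintro main} and \ref{thmintro Helly} in the hyperbolic case.}
Condition (Ac) follows from Lemma~\ref{lemma acyclic}, applied with $Y=\CCC_K$, $A=\AAA$ and the action of Lemma~\ref{lemma convex}(1). Condition (He) is part of Proposition~\ref{prop hyperbolic}. By Proposition~\ref{prop reduction}, Theorem~\ref{thmintro main} holds and all finite subgroups of $\wh G$ are tame. Proposition~\ref{prop hyperbolic} then yields Theorem~\ref{thmintro Helly}.
\hspace{\fill}$\Box$

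\medskip

\noindent
{\bf Proof of Corollary~\ref{corintro poset}.}
We derive the corollary from Theorem~\ref{thmintro main}, for either class of groups. Part (1) gives surjectivity. If $K,K'\leq G$ are finite and $q\inv Kq\leq K'$, part (2) gives $q=cg$ with $c\in\ol{C_G(K)}$ and $g\in G$, and then $g\inv kg=q\inv kq$ for all $k\in K$. This proves the statements on posets, centralisers and normalisers. By compactness, two finite subgroups that are conjugate in every finite quotient are conjugate in $\wh G$, and hence in $G$.
\hspace{\fill}$\Box$

\medskip

\noindent
{\bf Proof of Corollary~\ref{corintro toral}.}
Let $P_1,\dots,P_m$ be the peripheral subgroups. We use three facts about the fillings $G'=G/\la\!\la N_1,\dots,N_m\ra\!\ra$, which hold whenever each $N_i$ is a sufficiently deep normal subgroup of finite index in $P_i$.
\begin{itemize}
\item Each $P_i/N_i$ embeds in $G'$ (see \cite{Osin}).
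\item The group $G'$ is hyperbolic and virtually compact special (see \cite[Theorem~15.6]{Wise} or \cite{Ein}).
\item Each finite subgroup of $G'$ is conjugate into the image of a member of a finite list $H_1,\dots,H_r$, which does not depend on the filling and consists of the $P_i$ and of finite subgroups of $G$ (see \cite[\S 4]{AGM}).
\end{itemize}
As $G'$ is residually finite, the first fact shows that $\ol{P_i}=\wh{P_i}$.

Let $F\leq\wh G$ be finite. Any finite quotient $G/M$ factors through such a filling. Applying Theorem~\ref{thmintro main} to $G'$, we see that the image of $F$ in $G/M$ is conjugate into the image of some $H_j$. One index $j$ serves for a cofinal sequence of subgroups $M$. By compactness, $F$ is conjugate into $\ol{H_j}=\wh{H_j}$, and Lemma~\ref{lemma abelian} applies.
\hspace{\fill}$\Box$

\section{Coxeter groups}\label{section Coxeter}
We now take $G=W$, where $(W,S)$ is a Coxeter system. The action on $\VVV$ fails to be cocompact when $W$ has an irreducible affine parabolic subgroup of rank at least $3$ (see \cite{CM05}). We first describe the non-compact part of the quotient, and then wrap it around to obtain actions on finite sets.

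\subsection{Roots and vertices}
Let $\Phi\supseteq\Phi^+\supseteq\Pi=\{\alpha_s\ |\ s\in S\}$ be the standard root system, with bilinear form $B$ and with $B(\alpha,\alpha)=1$ for all roots. The height $\hgt$ of a vector is the sum of its coordinates. We write $\alpha\leq\beta$ if $w\inv\alpha>0$ implies $w\inv\beta>0$ for all $w\in W$. We use the following standard facts (see \cite{BH,Brink,HLR}).
\begin{itemize}
\item Two roots are comparable if and only if $B(\alpha,\beta)\geq 1$. Their walls cross if and only if $|B(\alpha,\beta)|<1$.
\item A positive root has connected support, and its nonzero coordinates are at least $1$. Only finitely many positive roots lie below a given height.
\end{itemize}

A vertex $x\in\VVV$ is an upward closed subset of $\Phi$ that contains exactly one root of each pair $\pm\alpha$ and differs from $\Phi^+$ in finitely many roots. The walls adjacent to $x$ are those of its minimal roots. We take $x_0:=\Phi^+$, and call the vertices $wx_0$ {\bf chambers}. A vertex is {\bf reduced} if it contains $\Pi$. Every $W$-orbit contains a reduced vertex, since if $\alpha_s\notin x$, then $sx$ has fewer negative roots than $x$.

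For $P\subseteq S$, let $\Phi_P$ be the set of roots with support in $P$, and let $P^\perp$ be the set of $s\in S\setminus P$ commuting with all of $P$. If $P$ is irreducible affine (rank $2$ is allowed), then $B$ is positive semidefinite on the span of $\Phi_P$. Its kernel there is spanned by a vector $\delta_P$ of height $1$, with positive coordinates on $P$. We have $B(\alpha_s,\delta_P)\leq 0$ for all $s$, with equality exactly when $s\in P\cup P^\perp$. In particular, all $W$-translates of $\delta_P$ have positive height.

An {\bf affine subsystem} is a set $\Psi=w\Phi_P$ with $P$ irreducible affine. We put $\delta_\Psi:=w\delta_P$ and $\Psi^\perp:=w\Phi_{P^\perp}$. These are well defined, because $W_P$ is conjugate to no other standard parabolic subgroup and has normaliser $W_{P\cup P^\perp}$ (see \cite[Lemma~3.3]{CM13}). The set $\Psi$ is a finite union of {\bf strings} $\alpha+\ZZ c\,\delta_\Psi$, where the step $c>0$ depends on the string. Each string is a chain, increasing in the direction of $\delta_\Psi$. Roots from two strings that are neither equal nor opposite have crossing walls.

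There is a constant $\epsilon>0$ such that the following hold for all $\Psi$ and all $\beta\in\Phi$:
\begin{align}
&\textrm{$B(\beta,\delta_\Psi)=0$ if $\beta\in\Psi\cup\Psi^\perp$, and $|B(\beta,\delta_\Psi)|\geq\epsilon$ otherwise;}\label{eq gap}\\
&\textrm{if $B(\beta,\delta_\Psi)<0$, then no $\alpha\in\Psi$ satisfies $\beta\leq\alpha$.}\label{eq side}
\end{align}
It suffices to check this for $\Psi=\Phi_P$. Then \eqref{eq gap} follows from the facts on supports and coordinates. In \eqref{eq side}, the root $\beta$ is positive and stays positive under $W_P$, whereas every root of $\Phi_P$ changes sign under $W_P$.

\begin{lemma}\label{lemma E}
Apart from finitely many exceptions, every positive root $\beta$ with $B(\beta,\alpha_s)<1$ for all $s\in S$ lies in $\Phi_P$ for some irreducible affine $P\subseteq S$.
\end{lemma}
\begin{proof}
Otherwise, there is a sequence of exceptions $\beta_i$ whose heights $h_i$ tend to infinity, and such that $\beta_i/h_i$ converges to a vector $\xi$. Then $B(\xi,\xi)=0$ and $B(\xi,\alpha_s)\leq 0$ for all $s$. Hence $B(\xi,\alpha_s)=0$ for all $s$ in the support $T$ of $\xi$. By the Perron--Frobenius theorem, the components $P$ of $T$ are affine, and $\xi$ is a positive combination of the $\delta_P$.

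Set $t_i:=-B(\beta_i,\xi)\geq 0$. The numbers $B(\beta_i,\alpha_s)$ with $s\in T$ are less than $1$, and a fixed positive combination of them equals $-t_i$. They are therefore $O(1+t_i)$ in absolute value. The vector $\eta_i:=\beta_i/h_i-\xi$ tends to $0$ and has nonnegative coordinates outside $T$. Hence
$$0<1/h_i=B(\beta_i,\xi)+B(\beta_i,\eta_i)\leq -t_i+o(1)(1+t_i),$$
and $t_i\to 0$. Let $P$ be a component of $T$. Since $0\leq -B(\beta_i,\delta_P)=O(t_i)$, \eqref{eq gap} gives $\beta_i\in\Phi_P\cup\Phi_{P^\perp}$ for large $i$. As the support of $\beta_i$ eventually meets $P$, we get $\beta_i\in\Phi_P$, a contradiction.
\end{proof}

The {\bf depth} of a vertex $x$ in $\Psi$ is
$$d_\Psi(x):=\inf_f\ \sup_{\alpha\in x\cap\Psi}\big(-f(\alpha)\big),$$
where $f$ runs over the linear forms on the span of $\Psi$ with $f(\delta_\Psi)=1$. We say that $x$ is {\bf deep} in $\Psi$ if $d_\Psi(x)>1/\epsilon$. Taking for $f$ a multiple of $\hgt\circ\, w\inv$ shows that the chamber $wx_0$ is nowhere deep. Also, no vertex is deep in a subsystem of rank $2$. Note that a vertex meets each string in a ray, which has a least element.

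\begin{lemma}\label{lemma deep}
Let $x$ be deep in $\Psi$.
\begin{itemize}
\item[(1)] The minimal roots of $x$ lie in $\Psi\cup\Psi^\perp$. Those in $\Psi$ are exactly the least elements of $x$ in the strings of $\Psi$.
\item[(2)] If $x$ is also deep in $\Psi'\neq\Psi$, then $\Psi'\subseteq\Psi^\perp$.
\item[(3)] Replacing $x\cap\Psi$ by any union of upward rays, one in each string, that contains exactly one root of each pair $\pm\alpha\in\Psi$, yields a vertex.
\end{itemize}
\end{lemma}
\begin{proof}
Write $\delta=\delta_\Psi$, and let $\beta\in\Phi$ satisfy $B(\beta,\delta)<0$. Using the form $f=B(\beta,\cdot)/B(\beta,\delta)$ and \eqref{eq gap}, we find $\alpha\in x\cap\Psi$ with $B(\beta,\alpha)>1$. By \eqref{eq side}, we have $\alpha<\beta$. So $\beta$ belongs to $x$ and is not minimal. Consequently, the roots of $x$ outside $\Psi\cup\Psi^\perp$ are exactly those with $B(\beta,\delta)<0$. By \eqref{eq side}, none of them lies below a root of $\Psi$, and the roots of $\Psi^\perp$ are not comparable with those of $\Psi$. This proves (1).

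The same remarks prove (3). Indeed, if $\alpha\in\Psi$ and $\alpha\leq\beta\notin\Psi$, then \eqref{eq side} applied to $-\beta\leq-\alpha$ gives $B(\beta,\delta)<0$, so that $\beta\in x$.

For (2), the least elements of $x$ in the strings of $\Psi'$ span the same space as $\Psi'$. By (1) they are minimal in $x$, and hence orthogonal to $\delta$. Thus $\Psi'\subseteq\Psi\cup\Psi^\perp$. As $\Psi'$ is irreducible, it lies in $\Psi$ or in $\Psi^\perp$. In the first case, symmetry gives $\Psi'=\Psi$.
\end{proof}

\begin{lemma}\label{lemma finite}
For each $d>0$, there is a finite set $\Theta_d\subseteq\Phi$ with the following property. If $x$ is reduced and $\alpha\in x$ is negative or minimal, then either $\alpha\in\Theta_d$, or $\alpha\in\Phi_P$ for an irreducible affine $P\subseteq S$ with $d_{\Phi_P}(x)>d$. In particular, the vertices whose depths are all at most $d$ form finitely many $W$-orbits.
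\end{lemma}
\begin{proof}
We may assume that $\alpha$ is not simple. Let $\beta=\pm\alpha$ be positive; it is not simple either. If $B(\beta,\alpha_s)\geq 1$ for some $s$, then $\alpha_s<\beta$. So $\beta$ is a non-minimal root of $x$, which is impossible. By Lemma~\ref{lemma E}, we may therefore assume that $\beta\in\Phi_P$ with $P$ irreducible affine.

Suppose that $d_{\Phi_P}(x)\leq d$, and choose $f$ with $f(\delta_P)=1$ and $f>-d-1$ on $x\cap\Phi_P$. As $\alpha_s\in x$ for $s\in P$, the form $f$ lies in a compact set depending only on $P$ and $d$. Let $c$ be the step of the string of $\beta$. Either $-\beta\in x$, or $\beta$ is minimal and $-\beta+c\,\delta_P\in x$. In both cases $f(\beta)<d+1+c$, which leaves finitely many possibilities for $\beta$.
\end{proof}

\subsection{Actions with finitely many orbits}
Let $\OOO$ be the ring generated by the numbers $2B(\alpha_s,\alpha_t)$. From now on, we only consider special subgroups $N$ that act trivially on $\OOO\Pi/3\OOO\Pi$. For $n\in N$ and $\alpha\in\Phi$, we then have $B(\alpha,n\alpha)\neq-1$. Moreover, the walls of $\alpha$ and $n\alpha$ do not cross, by (S1). Hence an element of $N$ that stabilises an affine subsystem stabilises each of its strings.

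Let $J\subseteq S$ be spherical, that is, let $W_J$ be finite. The group $H_J:=C_N(W_J)$ consists of the $n\in N$ that fix $\alpha_s$ for all $s\in J$. Let $\VVV_J$ be the set of vertices in which all these $\alpha_s$ are minimal roots. Let $A_J$ be the set of classes that commute with, and differ from, the class of $\alpha_s$ for each $s\in J$. By \eqref{eq adjacent}, the set $\VVV_J$ is invariant under $R_{A_J}$.

\begin{prop}\label{prop wrap}
There is a finite union $Y\subseteq\VVV_J$ of $H_J$-orbits, containing all the chambers of $\VVV_J$, and a right action $*$ of $R_{A_J}$ on $Y$ commuting with $H_J$, such that for all $y\in Y$ and $a\in A_J$:
\begin{itemize}
\item[(1)] $y*a=ya$ whenever $ya\in Y$;
\item[(2)] the walls adjacent to $y*a$ and those adjacent to $ya$ have the same classes.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Coordinates.} For each affine subsystem $\Psi$, with $\delta=\delta_\Psi$, choose one string from each opposite pair. Call these strings $\Sigma_1,\dots,\Sigma_m$, with steps $c_1,\dots,c_m$. We arrange that $\Sigma_1,\dots,\Sigma_l$ give a basis of the span of $\Psi$ modulo $\delta$, and that they contain every $\alpha_s\in\Psi$ with $s\in J$. This is possible because $B$ is positive definite on the span of $\Phi_J$, so that these roots are independent modulo $\delta$. Since the stabiliser of $\Psi$ in $N$ preserves each string, the choices can be made $H_J$-equivariantly.

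For a vertex $x$, let $x_i$ be its least element in $\Sigma_i$. Its least element in $-\Sigma_i$ is then $-x_i+c_i\delta$. For $j>l$, define $e_j(x)\in\RR$ by
$$x_j=\sum_{i\leq l}\lambda_{ji}x_i+e_j(x)\,c_j\delta,$$
where the $\lambda_{ji}$ do not depend on $x$. Set $e_\Psi(x):=\max_j|e_j(x)|$, or $0$ if $m=l$.

The form $f$ with $f(\delta)=1$ that vanishes on $x_1,\dots,x_l$ shows that $d_\Psi(x)\leq e_\Psi(x)\max_jc_j$. Conversely, if $f(\delta)=1$ and $f\geq -d$ on $x\cap\Psi$, then $-d\leq f(x_i)\leq d+c_i$ for all $i$, which bounds $e_\Psi(x)$ in terms of $d$. Crossing one wall changes each $e_j$ by at most a constant $\kappa$. Up to the action of $W$ there are finitely many choices of $\Psi$ and of its strings, so all these bounds are uniform. We may therefore fix a multiple $L>2\kappa$ of $[W:N]$ such that
\begin{equation}\label{eq L}
\textrm{if $e_\Psi(x)\geq L-2\kappa$, then $x$ is deep in $\Psi$.}
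\end{equation}

\emph{The set $Y$.} We say that $x$ is \emph{in range} at $\Psi$ if $-L\leq e_j(x)<L$ for all $j>l$. Let $Y$ be the set of vertices of $\VVV_J$ that are in range at every $\Psi$. It is $H_J$-invariant, and it contains the chambers of $\VVV_J$ by \eqref{eq L}. The depths are bounded on $Y$, so $Y$ meets finitely many $N$-orbits by Lemma~\ref{lemma finite}. If $y$ and $ny$ lie in $Y$, with $n\in N$, then $\alpha_s$ and $n\alpha_s$ are both minimal in $ny$ for each $s\in J$. By (S1) they are equal, and $n\in H_J$. Hence $Y$ is a finite union of $H_J$-orbits.

\emph{Shifts.} A \emph{shift} in $\Psi$ adds to each $x_j$ with $j>l$ an integer multiple of $2Lc_j\delta$, and leaves $x_1,\dots,x_l$ and $x\setminus\Psi$ unchanged. It changes each $e_j$ by a multiple of $2L$. Write $x\approx x'$ if $x$ and $x'$ are deep in the same subsystems, agree outside these subsystems, and differ by a shift on each of them. This is an equivalence relation, and each class contains at most one element of $Y$.

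Suppose that $z$ and $z'$ differ by a shift in a single $\Psi$, and are both deep in $\Psi$. Then $z\approx z'$ by Lemma~\ref{lemma deep}(2). By Lemma~\ref{lemma deep}(1), they have the same minimal roots outside $\Psi$, because the roots of $\Psi^\perp$ are not comparable with those of $\Psi$. Their minimal roots in any given string of $\Psi$ have the same class. Indeed, the product of the reflections in two consecutive roots of a string of step $c$ translates that string by $\pm2c\,\delta$, and the $L$-th power of this product lies in $N$. It follows that, for every $b\in\AAA$, the vertices $zb$ and $z'b$ again differ by a shift in $\Psi$. Also, if $z\in\VVV_J$ then $z'\in\VVV_J$, since the roots $\alpha_s\in\Psi$ with $s\in J$ are among $z_1,\dots,z_l$.

\emph{The action.} Let $y\in Y$ and $a\in A_J$, and put $z:=ya\in\VVV_J$. If $z\in Y$, set $y*a:=z$. Otherwise $z$ is out of range at some $\Psi$, and hence deep in $\Psi$. The shift that brings $z$ into range at $\Psi$ produces a vertex $z'$, by Lemma~\ref{lemma deep}(3). Since $y$ is in range, we have $e_\Psi(z')\geq L-\kappa$. So $z'$ is deep in $\Psi$, and $z\approx z'$.

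We claim that $z'\in Y$. If $z'$ were out of range at some $\Psi'\neq\Psi$, it would be deep in $\Psi'$, and $\Psi'$ would be disjoint from $\Psi$. But $z'$ agrees with $y$ outside $\Psi$, because the wall crossed from $y$ to $z$ belongs to $\Psi$. This contradicts $y\in Y$. We set $y*a:=z'$.

In both cases, $y*a$ is the unique element of $Y$ equivalent to $ya$. Properties (1) and (2) hold, and $*$ commutes with $H_J$. Now let $b\in A_J$. In the second case above, $zb$ and $z'b$ differ by a shift in $\Psi$, and they are both deep in $\Psi$ by \eqref{eq L}. So in both cases
$$(y*a)*b\approx(y*a)b\approx yab.$$
Hence $*$ inherits the defining relations of $R_{A_J}$ from the action on $\VVV$.
\end{proof}

\subsection{Finite subgroups}
The stabilisers of the cells of the Davis complex are parabolic subgroups. Hence a finite subgroup $K\leq W$ has a finite parabolic closure $\Pc(K)$, and $X^K=X^{\Pc(K)}$.

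\begin{lemma}\label{lemma Coxeter tame}
Condition {\rm (Ac)} holds, and every finite subgroup $K\leq W$ is tame.
\end{lemma}
\begin{proof}
For (Ac), it suffices to consider $K=W_J$ with $J$ spherical. Let $h\in H_J$ and $s\in J$. The edges $(1,s)$ and $(h,hs)$ of the Cayley graph are dual to the wall of $\alpha_s$, with $1$ and $h$ on the same side. Any wall separating $1$ from $h$ separates these two edges, and so crosses the wall of $\alpha_s$. Thus a minimal gallery from $1$ to $h$ only crosses classes in $A_J$. Its chambers lie in $\VVV_J$, and hence in the set $Y$ of Proposition~\ref{prop wrap}. Therefore $\varphi(h)\in R_{A_J}$ and $x_0*\varphi(h)=hx_0$, and Lemma~\ref{lemma acyclic} applies.

By Lemma~\ref{lemma Smith}, finite cyclic subgroups are tame. So for each $k\in K$, the set $\wh X^k=\ol{X^k}$ is fixed pointwise by $\Pc(k)$. Hence $\wh X^K$ is fixed by the group $K_1:=\la\Pc(k)\ |\ k\in K\ra$. This is a reflection subgroup of the finite group $\Pc(K)$, and it contains $K$. A Coxeter element $c$ of $K_1$ has the same fixed subspace as $K_1$ in the reflection representation of $\Pc(K)$, so $\Pc(c)=\Pc(K)$. Thus $\wh X^K\subseteq\wh X^c=\ol{X^c}=\ol{X^K}$.
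\end{proof}

Virtually abelian subgroups of $W$ are closed in the profinite topology, by \cite[Lemma~4.5]{CM13}. Applying this to their finite index subgroups, we see that their closures in $\wh W$ are their profinite completions. In particular, if all components of $I\subseteq S$ are affine, then $\ol{W_I}\cap W=W_I$, and the product $\ol{W_I}\,W_{I^\perp}$ is direct.

\begin{prop}\label{prop Coxeter Helly}
Let $F_1,\dots,F_k\leq\wh W$ be such that all the groups $\la F_i,F_j\ra$ are finite and tame. Then $\la F_1,\dots,F_k\ra$ is conjugate to a subgroup of $\ol{W_I}\times W_{I^\perp}$, for some (possibly empty) $I\subseteq S$ whose components are all affine of rank at least $3$.
\end{prop}
\begin{proof}
Write $F_i=q_iK_iq_i\inv$, where $\Pc(K_i)=W_{J_i}$ is standard and finite. The group $\la F_1,\dots,F_k\ra$ lies in the group generated by the elements $t_{i,s}:=q_isq_i\inv$ with $s\in J_i$.

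For $s\in S$, let $D_s\subseteq W$ be the union of the cosets of finite standard parabolic subgroups that are stabilised by $s$. These cosets are the vertices of $X^s$. For $s\in J_i$ we have $\wh X^{F_i}=q_i\ol{X^{K_i}}\subseteq q_i\ol{X^s}$. A vertex of $\wh X$ is a finite coset in $\wh W$, so a vertex fixed by $\la F_i,F_j\ra$ is contained in both $q_i\ol{D_s}$ and $q_j\ol{D_{s'}}$, for all $s\in J_i$ and $s'\in J_j$. Thus the sets $q_i\ol{D_s}$ pairwise intersect.

Fix $N$, and let $a_s$ be the class of the wall of $\alpha_s$. As $X^s$ is connected, any element of $D_s$ is joined to $1$ by a path through cells stabilised by $s$. Every wall of such a cell equals or crosses the wall of $\alpha_s$. Hence $\varphi(D_s)\subseteq R_{\st(a_s)}$. Setting $a_{i,s}:={}^{q_i}a_s$, we obtain from \eqref{eq phi} that
$$\varphi(q_i\ol{D_s})\subseteq\varphi(q_i)\ol{R_{\st(a_{i,s})}}.$$
By Lemma~\ref{lemma Helly R}, these cosets have a common point $r\in\wh R$.

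Let $Y$ be given by Proposition~\ref{prop wrap} for $J=\emptyset$. Then $\wh R$ acts on the finite set $N\backslash Y$. Since $Y$ contains all chambers, $\varphi(q_i)$ sends $Nx_0$ to the orbit of $wx_0$, for any $w\in W$ congruent to $q_i$ modulo $\ol N$. This chamber is adjacent to a wall of class $a_{i,s}$. By \eqref{eq adjacent} and Proposition~\ref{prop wrap}(2), being adjacent to a wall of class $a$ is preserved by the action $*$ of $R_{\st(a)}$. A vertex $y_N$ in the orbit $Nx_0*r$ is therefore adjacent to a wall of class $a_{i,s}$ for all pairs $(i,s)$ simultaneously. The reflection in that wall is congruent to $t_{i,s}$ modulo $\ol N$.

Write $y_N=w_Ny'_N$ with $y'_N$ reduced. Then $w_N\inv t_{i,s}w_N$ is congruent modulo $\ol N$ to the reflection in a minimal root $\beta_{N,i,s}$ of $y_N'$. Let $I_N$ be the union of the irreducible affine $P\subseteq S$ such that $y'_N$ is deep in $\Phi_P$. By Lemma~\ref{lemma deep}(2), these sets $P$ are the components of $I_N$, and they have rank at least $3$. By Lemmas~\ref{lemma deep}(1) and \ref{lemma finite}, each $\beta_{N,i,s}$ lies in $\Phi_{I_N}$ or in $\Theta_{1/\epsilon}\cap\Phi_{I_N^\perp}$.

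Now let $N$ run through a cofinal decreasing sequence. After passing to a subsequence, $I_N=I$ is constant and $w_N$ converges to some $q\in\wh W$. We may also assume, for each $(i,s)$, that $\beta_{N,i,s}$ either always lies in $\Phi_I$ or is a constant root of $\Phi_{I^\perp}$. In the limit, each $q\inv t_{i,s}q$ lies in $\ol{W_I}$ or in $W_{I^\perp}$.
\end{proof}

\noindent
{\bf Proof of Theorems~\ref{thmintro main} and \ref{thmintro Helly} in the Coxeter case.}
Condition (Ac) holds by Lemma~\ref{lemma Coxeter tame}. Let $F=\la F_1,\dots,F_k\ra$ be as in (He). By Proposition~\ref{prop Coxeter Helly}, we may assume that $F\leq\ol{W_I}\times W_{I^\perp}$. The projection $K$ of $F$ to the second factor is finite, so $F$ lies in the closure of the virtually abelian group $W_I\times K$. By Lemma~\ref{lemma abelian}, $F$ is conjugate to a subgroup of $W$, and it is then tame by Lemma~\ref{lemma Coxeter tame}. This proves (He).

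By Proposition~\ref{prop reduction}, Theorem~\ref{thmintro main} holds and all finite subgroups of $\wh W$ are tame. Under the hypothesis of Theorem~\ref{thmintro Helly}, the set $I$ in Proposition~\ref{prop Coxeter Helly} must be empty, which proves that theorem.
\hspace{\fill}$\Box$

\end{document}
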